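\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{question}{Question}
\newtheorem*{lemA}{Lemma A.1}
\newtheorem*{corA}{Corollary A.2}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{notation}{Notation}
\newtheorem{rem}[thm]{Remark}

\newcommand{\PP}{\mathbb P}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\Oo}{\mathcal O}
\newcommand{\Aa}{\mathcal A}
\newcommand{\Mbar}{\overline M}
\newcommand{\pt}{\mathrm{pt}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}

\title{Movable curves and the degree of Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
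Let $X$ be a complex Fano manifold of dimension $n$ and let $N$ be the
dimension of the part of its cohomology spanned by algebraic cycles. We show
that the closed cone generated by the free rational curves of $X$ is spanned by
finitely many integral classes of anticanonical degree at most $N$. Combined
with a recent theorem of Xu, this gives an effective cone theorem for movable
curves. The bound is attained by the projective space.

As an application, we prove that the $n$-th root of $(-K_X)^n$ is at most
$\frac12(n+1)^2N$. The exponent of $N$ is optimal. If the ring of algebraic
classes has $O(n)$ generators, the degree is therefore at most $\exp(O(n^2))$.
If this ring is generated by divisors and the Picard number $\rho$ is fixed, the
$n$-th root of the degree is $O(n^{\rho+2})$.
\end{abstract}

\section*{Introduction}

The boundedness of Fano manifolds of a given dimension rests on an estimate of
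their anticanonical degree. For Picard number one, such estimates go back to
Nadel \cite{Na}, Campana \cite{Ca} and Koll\'ar, Miyaoka and Mori. The last
three authors treated the general case in \cite{KMM}, by smoothing long chains
of rational curves; their bound is doubly exponential in the dimension. The
manifolds of large degree that we know are towers of projective bundles, see
\cite{De}, and they stay very far from this bound. In these towers the degree
and the cohomology become large together. We prove here that a large degree
always forces a large cohomology.

Let $X$ be a Fano manifold of dimension $n$ and Picard number $\rho$. We write
$\Aa(X)\subset H^*(X,\CC)$ for the subring spanned by the classes of
subvarieties, and put
\[
  \delta(X)=\big((-K_X)^n\big)^{1/n},\qquad N(X)=\dim\Aa(X).
\]
Thus $n+1\le N(X)\le\sum_p h^{p,p}(X)$. It is known that $\delta(X)\le n(n+1)$
if $\rho=1$ (see \cite{Ko}, V.2), and that $\delta(X)\le n+1$ if $X$ is
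K\"ahler--Einstein (see \cite{Fu}). Debarre constructed in \cite{De} toric
examples with $\delta(X)\ge c_\rho\, n^\rho/(\log n)^{\rho-1}$. For toric
manifolds of fixed Picard number he also gave an upper bound which is polynomial
in $n$. When $\rho$ grows with $n$, towers reach the degree $3^{n^2/6}$. Two
problems arise for general Fano manifolds:
\begin{itemize}
\item[(a)] Is $\delta(X)$ bounded by a polynomial in $n$ when $\rho$ is fixed?
\item[(b)] Is $(-K_X)^n$ at most $\exp(O(n^2))$?
\end{itemize}
Our main estimate holds for every Fano manifold:
\[
  \delta(X)\le \tfrac12\,(n+1)^2\,N(X).
\]
It answers (a) when $\Aa(X)$ is generated by divisors, and (b) when $\Aa(X)$ has
$O(n)$ generators. We do not settle (a) or (b) without a hypothesis on the
cohomology.

In Section \ref{s1} we attach to each curve class a Gromov--Witten invariant
which detects free rational curves, Proposition \ref{positive}. We read this
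invariant as the equivariant volume of a space of based maps, following Givental
\cite{Gi} and Braverman \cite{Br}. To our knowledge, the idea of bounding it
from below by means of free curves, in order to learn about the spectrum of
quantum multiplication, is due to the proof of the generalized Mukai conjecture
in \cite{OA}. No result of that paper is used.

Section \ref{s2} contains the cone theorem, Theorem \ref{cone}. The growth of
the above invariants is governed by an eigenvalue of an $N\times N$ matrix
(cf.~\cite{GGI}), and the extremal rays are read off from its characteristic
polynomial. For toric varieties, a relation between such eigenvalues and the
minimal model program was described in \cite{GW}. The cone of movable curves of
a Fano manifold is known to be rational polyhedral, see \cite{Ba}, \cite{Ar},
\cite{BCHM}. What is new in Corollary \ref{movable} is the bound for the degrees
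of its generators.

In Section \ref{s3} we use the cone theorem to find a movable class for which
all the slopes of $T_X$ are bounded from below, Proposition \ref{slope}. The
estimate of the degree, Theorem \ref{degree}, follows by a count of jets. This
last step is in the tradition of Bogomolov and of Ran and Clemens \cite{RC},
with orders of vanishing averaged as in \cite{Fu}.

Section \ref{s4} lists what remains open. In the Appendix we estimate the degree
of Debarre's towers and check that $N(X)$ cannot be replaced by a smaller power
of it.

All varieties are complex. Curve classes are taken modulo numerical equivalence,
and a class is \emph{integral} if it is that of a $1$-cycle with integer
coefficients. The \emph{degree} of a class $\gamma$ is
$d(\gamma)=-K_X\cdot\gamma$.

\section{Free curves and point descendants}\label{s1}

Let $X$ be a Fano manifold of dimension $n$. A non-constant morphism
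$f:\PP^1\to X$ is \emph{free} if $f^*T_X$ is globally generated, and \emph{very
free} if $f^*T_X$ is ample. We call $f_*[\PP^1]$ a \emph{free class} when $f$ is
free. A free class has degree at least $2$, and its positive multiples are free
classes too.

We shall use three standard facts, see \cite{Ko}, II.3.11, II.3.7 and IV.3.9,
together with \cite{KMM}. Every rational curve through a very general point of
$X$ is free. A general deformation of a free curve misses a given closed subset
of codimension at least $2$. Any two points of $X$ lie on a very free curve.

For Gromov--Witten invariants of genus zero we refer to \cite{CK}, Chapters 7, 8
and 10. The class of a point is denoted by $\pt$.

\begin{notation}
Let $\beta$ be an integral class of degree $d\ge2$. We put
\[
  a_\beta=\langle\tau_{d-2}(\pt)\rangle_\beta
  =\int_{[\Mbar_{0,1}(X,\beta)]^{\vir}}\psi^{d-2}\,\mathrm{ev}^*(\pt).
\]
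If $d=1$, we put $a_\beta=0$.
\end{notation}

\begin{pro}\label{positive}
Let $m$ be a positive integer such that $-mK_X$ is very ample, and let $\beta$
be an integral class of degree $d\ge1$. Then:
\begin{itemize}
\item[\rm(i)] If $\beta$ is not a free class, $a_\beta=0$.
\item[\rm(ii)] If $\beta$ is a free class, $a_\beta\ge(md)^{-d}$.
\end{itemize}
\end{pro}

\begin{proof}
We embed $X$ in $\PP^r$ by $|-mK_X|$ and choose coordinates so that
$x=[1:0:\dots:0]$ is a very general point of $X$. Put $e=md$. The graph space
\[
  \mathcal G=\Mbar_{0,0}\big(X\times\PP^1,(\beta,1)\big)
\]
has virtual dimension $n+d$. A point of $\mathcal G$ consists of a morphism
$f:\PP^1\to X$, together with non-constant trees of rational curves attached at
distinct points $t_1,\dots,t_k\in\PP^1$. We denote by $d_1,\dots,d_k$ the
degrees of these trees. The group $T=\CC^*$ acts on $\PP^1$, with weight $z$ on
the tangent line at $0$, hence on $\mathcal G$. There is an equivariant morphism
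\[
  u:\mathcal G\longrightarrow
  \PP\big(H^0(\PP^1,\Oo(e))^{\oplus(r+1)}\big)
\]
that sends such a point to the forms defining $f$, multiplied by
$\prod_i(t-t_i)^{md_i}$; see \cite{Gi} and \cite{LLY}, Lemma 2.6.

In the target of $u$, consider the affine space $V$ of all $(p_0,\dots,p_r)$
such that $p_0$ is monic of degree $e$ in $t$ and $\deg p_j<e$ for $j\ge1$. It
is a representation of $T$ with origin $o=(t^e,0,\dots,0)$, and its weights
belong to $\{z,2z,\dots,ez\}$. The inverse image $\mathcal B=u^{-1}(V)$ is
proper over $V$. It is the fibre over $x$ of the evaluation at $\infty$, which
is defined on the open part of $\mathcal G$ where no tree is attached at
$\infty$. So Gysin pull-back gives an equivariant class $[\mathcal B]^{\vir}$ of
dimension $d$. We shall compute its image in $V$ in two ways.

At a fixed point of $\mathcal B$, the morphism $f$ is constant and there is a
single tree, attached at $0$. The corresponding fixed locus of $\mathcal G$ is
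$\Mbar_{0,1}(X,\beta)$, and the Euler class of its virtual normal bundle is
$z(z-\psi)$. The localization formula of \cite{GP} gives
\begin{equation}\label{loc}
  u_*[\mathcal B]^{\vir}=a_\beta\,z^{-d}\,[o]
\end{equation}
in $A^T_*(V)\otimes\QQ(z)$, a one-dimensional space with basis $[o]$.

Next, let $\mathcal B^\circ\subset\mathcal B$ be the open subset where $k=0$. It
parametrises the morphisms of class $\beta$ with $f(\infty)=x$. These are all
free. Hence $\mathcal B^\circ$ is smooth of dimension $d$, and the virtual class
restricts to its fundamental class. It is non-empty exactly when $\beta$ is a
free class. Moreover, $u$ is injective on $\mathcal B^\circ$.

\medskip
\noindent\emph{Claim:} $u(\mathcal B-\mathcal B^\circ)$ has dimension less than
$d$.

We may fix $k\ge1$, the degrees $d_i$ and the class $\beta'$ of $f$, since there
are finitely many choices. As $f(\infty)=x$, the morphism $f$ is constant or
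free, so it depends on $d(\beta')$ parameters. Let $W\subset X$ be the union of
the rational curves of degree $1$. It is closed and does not contain $x$, so
$f^{-1}(W)$ is finite. If $d_i=1$, the point $t_i$ lies in this finite set. If
$d_i\ge2$, it depends on at most one parameter. The image under $u$ is
determined by $f$ and the $t_i$, so it depends on at most
\[
  d(\beta')+\sum_i(d_i-1)=d-k
\]
parameters. This proves the claim.

\medskip
Thus the closed set $u(\mathcal B)\subset V$ has dimension at most $d$, and its
$d$-dimensional components $Z_1,\dots,Z_s$ are the closures of the images of the
components of $\mathcal B^\circ$. The group $A^T_d(u(\mathcal B))$ is freely
generated by the $[Z_i]$. Restricting to the complement of
$u(\mathcal B-\mathcal B^\circ)$, we find
\[
  u_*[\mathcal B]^{\vir}=[Z_1]+\dots+[Z_s].
\]
If $\beta$ is not free, then $s=0$ and (i) follows from (\ref{loc}).

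If $\beta$ is free, then $s\ge1$. A general one-parameter subgroup of the
diagonal torus of $V$ commutes with $T$ and degenerates each $Z_i$ to a non-zero
effective sum of $d$-dimensional coordinate subspaces. Such a subspace, with
weights $w_1z,\dots,w_dz$, has class $(w_1\cdots w_d)^{-1}z^{-d}[o]$. Since
$1\le w_j\le e$, formula (\ref{loc}) gives $a_\beta\ge e^{-d}$.
\end{proof}

\section{An effective cone theorem}\label{s2}

In this section we bound the degrees of the extremal rays of the cone of free
curves. We write $\Aa=\Aa(X)$ and $N=N(X)$.

\begin{definition}
We denote by $\Delta\subset N_1(X)_\RR$ the closed convex hull of the points
$\beta/d(\beta)$, where $\beta$ runs over the free classes.
\end{definition}

The set $\Delta$ is non-empty, and it is compact because $-K_X$ is ample.
Effective divisors are non-negative on it.

We first put the numbers $a_\beta$ into a linear recurrence. Let
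$q:\beta\mapsto q^\beta\in\CC^*$ be a character of the lattice of integral
classes, and let $A(q)$ be the small quantum multiplication by $c_1=c_1(X)$:
\[
  \int_X A(q)\alpha\cup\varphi
  =\sum_\beta q^\beta\langle c_1,\alpha,\varphi\rangle_\beta .
\]
The sum is finite since $X$ is Fano. The coefficient of $q^\beta$ in $A(q)$ is
given by an algebraic correspondence which raises the dimension of cycles by
$d(\beta)-1$. So $A(q)$ preserves $\Aa$, and from now on we regard it as an
endomorphism of $\Aa$.

Let $\nu$ be the endomorphism of $\Aa$ that multiplies the class of a
$j$-dimensional cycle by $j$. Replacing each $q^\beta$ by $t^{d(\beta)}q^\beta$
turns $A(q)$ into $t\cdot t^{\nu}A(q)t^{-\nu}$. Hence the characteristic
polynomial has the form
\begin{equation}\label{char}
  \det(\lambda-A(q))=\sum_{\beta\in S}c_\beta\,q^\beta\lambda^{N-d(\beta)},
  \qquad c_\beta\ne0,
\end{equation}
where $S$ is a finite set of integral classes with $0\le d(\beta)\le N$.

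For $k\ge1$ we put
\[
  b_k(q)=k!\sum_{d(\beta)=k}a_\beta\,q^\beta,
  \qquad R(q)=\limsup_{k\to\infty}|b_k(q)|^{1/k}.
\]

\begin{lem}\label{growth}
The number $R(q)$ is finite. If it is not zero, it is the modulus of an
eigenvalue of $A(q)$.
\end{lem}

\begin{proof}
For $\beta\ne0$ and $k\ge1$, define $y_{\beta,k}$ by
$\int_X y_{\beta,k}\cup\varphi=\langle\tau_{k-1}(\pt),\varphi\rangle_\beta$. It
is an algebraic class of dimension $d(\beta)-k$. Put $y_0=\pt$ and
$y_k=\sum_\beta q^\beta y_{\beta,k}$, a finite sum. The string equation gives
$k!\int_Xy_k=b_k(q)$ for $k\ge 1$.

As $c_1\cup\pt=0$, the divisor equation reads
\[
  \langle\tau_{k-1}(\pt),c_1,\varphi\rangle_\beta
  =d(\beta)\,\langle\tau_{k-1}(\pt),\varphi\rangle_\beta .
\]
Multiply by $q^\beta$ and sum over $\beta\ne0$. The right-hand side becomes
$\int_X(k+\nu)y_k\cup\varphi$. The left-hand side becomes
$\int_XA(q)y_{k-1}\cup\varphi$; for $k=1$ this is the definition of $A(q)$, and
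for $k\ge2$ it is the topological recursion relation. So, with $A=A(q)$, the
classes $w_k=k!\,y_k$ satisfy
\[
  (k+\nu)\,w_k=k\,A\,w_{k-1}\qquad(k\ge1).
\]

The eigenvalues of $\nu$ are non-negative, so $w_k$ grows at most exponentially
and $R(q)$ is finite. Since $\nu w_0=0$, the series $w(t)=\sum_kw_kt^k$ solves
\[
  (1-tA)\,t\,w'(t)=(tA-\nu)\,w(t).
\]
Therefore $w$, and with it $b(t)=\int_Xw(t)$, can be continued along any path
that avoids $0$ and the inverses of the non-zero eigenvalues of $A$. If
$R(q)>0$, the series $b(t)$ has a singular point on its circle of convergence
$|t|=1/R(q)$. That point is the inverse of an eigenvalue.
\end{proof}

\begin{thm}\label{cone}
Let $X$ be a Fano manifold. Then $\Delta$ is a polytope, and each of its
vertices has the form $\gamma/d(\gamma)$, where $\gamma$ is an integral class
with $0<d(\gamma)\le N$.
\end{thm}

\begin{proof}
For $G\in N^1(X)_\RR$, let $h(G)=\max_{v\in\Delta}G\cdot v$. For real $s\ge0$ we
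consider the character $q_s^\beta=\exp(s\,G\cdot\beta)$.

All the $a_\beta$ are non-negative, and only free classes contribute to $b_k$,
by Proposition \ref{positive}. Hence $b_k(q_s)\le\exp(sk\,h(G))\,b_k(q_0)$. On
the other hand, let $\beta$ be a free class and let $k$ be a multiple of
$d(\beta)$. Applying Proposition \ref{positive} to the multiple of $\beta$ of
degree $k$, and using $k!\ge(k/3)^k$, we get
\[
  b_k(q_s)\ge(3m)^{-k}\exp\big(sk\,G\cdot\beta/d(\beta)\big).
\]
We take $k$-th roots, and then the supremum over $\beta$. The result is
\begin{equation}\label{two}
  \frac1{3m}\,\exp(s\,h(G))\le R(q_s)\le R(q_0)\exp(s\,h(G)).
\end{equation}

By Lemma \ref{growth}, $A(q_s)$ has an eigenvalue $\lambda_s$ of modulus
$R(q_s)$. We substitute $(q_s,\lambda_s)$ in (\ref{char}). By (\ref{two}), the
modulus of the term indexed by $\beta$ lies between two positive multiples,
independent of $s$, of
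\[
  \exp\big(s\,[\,G\cdot\beta+(N-d(\beta))\,h(G)\,]\big).
\]
The terms add up to zero for every $s$, so no single one of them can dominate as
$s\to\infty$. Thus there are distinct $\beta,\beta'\in S$ with
\[
  G\cdot(\beta-\beta')=d(\beta-\beta')\,h(G).
\]
If $G$ is not orthogonal to any non-zero difference of elements of $S$, this
forces $d(\beta-\beta')\ne0$. For such $G$ we conclude that $h(G)=G\cdot v$ for
some $v$ in the finite set
\[
  \Gamma=\big\{\gamma/d(\gamma)\ \big|\
  \gamma=\beta-\beta',\ \ \beta,\beta'\in S,\ \ d(\gamma)>0\big\}.
\]
Note that $d(\gamma)\le N$ for each such $\gamma$.

We further discard the finitely many hyperplanes on which two elements of
$\Gamma$ take the same value. As $h$ is continuous, near each remaining $G$ it
coincides with the linear form given by a single $v\in\Gamma$. If
$v'\in\Delta$ realises the maximum $h(G)$, then $G'\cdot(v-v')\ge0$ for all $G'$
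near $G$, with equality at $G$. So $v=v'\in\Delta$. It follows that $\Delta$ and
the convex hull of $\Gamma\cap\Delta$ have the same support function on a dense
set. Hence they are equal.
\end{proof}

For $X=\PP^n$ we have $N=n+1$, which is the degree of a line. So the bound is
attained in every dimension. The next consequence is the one needed in Section
\ref{s3}.

\begin{cor}\label{gap}
Let $G$ be a divisor with integer coefficients which is positive on some free
class. Then $G\cdot v\ge1/N$ for some $v\in\Delta$.
\end{cor}

\begin{proof}
$G$ is positive on some vertex $\gamma/d(\gamma)$, and $G\cdot\gamma$ is an
integer.
\end{proof}

\begin{cor}
If $D$ is an effective $\QQ$-divisor numerically equivalent to $-K_X$, all its
coefficients are at most $N$.
\end{cor}

\begin{proof}
Let $G$ be a component of $D$, with coefficient $c$. A very free curve joining a
point of $G$ to a point outside $G$ meets $G$ positively. With $v$ as in
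Corollary \ref{gap}, we get $1=D\cdot v\ge c\,G\cdot v\ge c/N$.
\end{proof}

To pass from free curves to all movable curves, we quote two results. They are
used only in Corollary \ref{movable}. Recall from \cite{BDPP} that the closed
cone of movable curves is dual to the cone of pseudo-effective divisors.

\begin{thm}[cf.~\cite{BCHM}, Corollary 1.3.5]\label{bchm}
The cone of movable curves of a Fano manifold $X$ is rational polyhedral. For
each of its extremal rays there is a log minimal model program
$\pi:X\dashrightarrow Y$ for a klt pair, ending with a Mori fibre space
$Y\to Z$, such that the ray is spanned by the numerical pull-back of a curve in
a fibre.
\end{thm}

\begin{thm}[cf.~\cite{Xu}]\label{xu}
The smooth locus of a klt Fano variety contains a free rational curve.
\end{thm}

\begin{cor}\label{movable}
Let $X$ be a Fano manifold.
\begin{itemize}
\item[\rm(i)] The cone of movable curves of $X$ is spanned by integral classes
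of degree at most $N$.
\item[\rm(ii)] If $L$ is a big divisor, the least $t$ such that $K_X+tL$ is
pseudo-effective is a rational number whose numerator is at most $N$.
\end{itemize}
\end{cor}

\begin{proof}
Consider an extremal ray, and let $Y\to Z$ be as in Theorem \ref{bchm}. A
general fibre is a klt Fano variety. The curve given by Theorem \ref{xu} is also
free in the smooth locus of $Y$, the normal bundle of the fibre being trivial.
The map $\pi^{-1}$ is an open immersion outside a subset of codimension at least
$2$ in $Y$. So a general deformation of the curve lifts to a free curve of $X$,
whose class spans the given ray. Hence the movable cone is the cone over
$\Delta$, and (i) follows from Theorem \ref{cone}. The number in (ii) is the
maximum of $d(\gamma)/(L\cdot\gamma)$ over the generators $\gamma$ given by (i).
\end{proof}

\section{The anticanonical degree}\label{s3}

The aim of this section is to bound $\delta(X)$. We start by choosing a point of
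$\Delta$ at which the tangent bundle is not too unstable.

\begin{pro}\label{slope}
Put $\eta=\dfrac{2}{n(n+1)N}$. There is $v\in\Delta$ such that
\[
  c_1(Q)\cdot v\ge\eta\,\rk Q
\]
for every torsion-free quotient $Q$ of $T_X$.
\end{pro}

\begin{proof}
Let $Q\ne0$ be such a quotient. A general free curve misses the locus where $Q$
is not locally free, and the restriction of $Q$ to it is a quotient of that of
$T_X$. So $c_1(Q)$ is non-negative on $\Delta$, and it is positive on very free
curves. By Corollary \ref{gap},
\begin{equation}\label{quot}
  \max_{v\in\Delta}\,c_1(Q)\cdot v\ge1/N .
\end{equation}

Suppose that the statement is false. Since $\Delta$ is compact, there are
finitely many quotients $Q_1,\dots,Q_l$ such that, at each point of $\Delta$,
one of the affine functions $c_1(Q_i)\cdot v-\eta\rk Q_i$ is negative. These
functions map $\Delta$ to a compact convex subset of $\RR^l$ disjoint from the
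closed positive orthant. By separation, some combination of them with
non-negative coefficients is negative on all of $\Delta$. We may take the
coefficients to be integers. Allowing repetitions, we obtain a finite family of
saturated subsheaves $F_i\subset T_X$ with
\begin{equation}\label{sum}
  \sum_ic_1(T_X/F_i)\cdot v<\eta\,\sigma\quad\text{for all }v\in\Delta,
  \qquad\text{where }\sigma=\sum_i\rk(T_X/F_i)>0.
\end{equation}

\medskip
\noindent\emph{Claim:} We may assume that the $F_i$ are totally ordered by
inclusion.

If two members $F$ and $F'$ are not comparable, we replace them by $F\cap F'$
and the saturation of $F+F'$. In view of the exact sequence
\[
  0\longrightarrow F\cap F'\longrightarrow F\oplus F'\longrightarrow F+F'
  \longrightarrow0,
\]
the sum of the ranks does not change, while the sum of the first Chern classes
increases by an effective divisor. So (\ref{sum}) still holds, with the same
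$\sigma$. As $F$ and $F'$ are saturated, the rank of $F\cap F'$ is less than
both their ranks. Hence the bounded integer $\sum_i(\rk F_i)^2$ increases
strictly, and the process stops. This proves the claim.

\medskip
In a chain of saturated subsheaves, two members of the same rank coincide. For
$1\le r\le n$, let $m_r$ be the number of members whose quotient has rank $r$.
Every term on the left of (\ref{sum}) is non-negative, so (\ref{quot}) yields
$m_r<N\eta\sigma$ for each $r$. Then
\[
  \sigma=\sum_{r=1}^nr\,m_r<\frac{n(n+1)}2\,N\eta\sigma=\sigma,
\]
a contradiction.
\end{proof}

For a movable class $v$ and a vector bundle $E$, let $\mu_v^{\max}(E)$ be the
supremum of $c_1(F)\cdot v/\rk F$ over the non-zero coherent subsheaves $F$ of
$E$. We recall the tensor product theorem in this setting.

\begin{thm}[cf.~\cite{GKP}, Theorem 4.2]\label{tensor}
Let $E$ and $E'$ be vector bundles on a projective manifold and let $v$ be a
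class in the closed cone of movable curves. Then
$\mu_v^{\max}(E\otimes E')=\mu_v^{\max}(E)+\mu_v^{\max}(E')$.
\end{thm}

\begin{thm}\label{degree}
Every Fano manifold $X$ of dimension $n$ satisfies
\[
  (-K_X)^n\le\Big(\tfrac12\,(n+1)^2\,N(X)\Big)^n .
\]
\end{thm}

\begin{proof}
Let $v$ and $\eta$ be as in Proposition \ref{slope}, and recall that $d(v)=1$.
By duality, $\mu_v^{\max}(\Omega^1_X)\le-\eta$. As $S^j\Omega^1_X$ is a direct
summand of $(\Omega^1_X)^{\otimes j}$, Theorem \ref{tensor} gives
\begin{equation}\label{sym}
  \mu_v^{\max}\big(S^j\Omega^1_X\otimes\Oo_X(-kK_X)\big)\le k-j\eta .
\end{equation}

Let $H=H^0(X,-kK_X)$. We filter the trivial bundle $E_0=H\otimes\Oo_X$ by taking
for $E_j$, $j\ge1$, the kernel of the natural map to the bundle of
$(j-1)$-jets of $\Oo_X(-kK_X)$. Then $E_j=0$ for large $j$, and $E_j/E_{j+1}$ is
a subsheaf of $S^j\Omega^1_X\otimes\Oo_X(-kK_X)$. Its rank $h_j$ satisfies
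\[
  h_j\le\binom{n+j-1}{n-1},\qquad\sum_jh_j=\dim H .
\]
The first Chern classes of the graded pieces add up to zero. So (\ref{sym})
gives $0\le\sum_jh_j(k-j\eta)$, that is
\begin{equation}\label{average}
  \sum_jj\,h_j\le\frac k\eta\,\dim H .
\end{equation}

We now let $k$ tend to infinity, and write $\delta=\delta(X)$. Then
$\dim H\sim(\delta k)^n/n!$. Let $J$ be the largest integer with
$\binom{n+J}n\le\dim H$, so that $J\sim\delta k$. Under the above constraints on
the $h_j$, the sum $\sum jh_j$ is smallest when the first $h_j$ are as large as
possible. Therefore
\[
  \sum_jj\,h_j\ \ge\ \sum_{j\le J}j\binom{n+j-1}{n-1}
  \ \sim\ \frac n{n+1}\,\delta k\,\dim H .
\]
Comparing with (\ref{average}), we get
$\delta\le\dfrac{n+1}{n\eta}=\tfrac12(n+1)^2N$.
\end{proof}

We can now return to problems (a) and (b) of the Introduction.

\begin{cor}\label{generators}
Let $X$ be a Fano manifold of dimension $n$ such that the algebra $\Aa(X)$ is
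generated by $g$ homogeneous classes. Then
$\delta(X)\le\frac12(n+1)^2\binom{n+g}g$. In particular:
\begin{itemize}
\item[\rm(i)] If $\Aa(X)$ is generated by divisors, then
$\delta(X)\le\frac12(n+1)^{\rho+2}$.
\item[\rm(ii)] If $g\le cn$, then $(-K_X)^n\le(n+1)^{2n}\,2^{(c+1)n^2}$.
\end{itemize}
\end{cor}

\begin{proof}
$\Aa(X)$ is spanned by the monomials of degree at most $n$ in the generators.
Their number is $\binom{n+g}g$, which is at most $(n+1)^g$ and at most
$2^{n+g}$.
\end{proof}

By Corollary A.2, the exponent $\rho+2$ in (i) cannot be lowered below $\rho$,
and the order $n^2$ of the exponent in (ii) is optimal as soon as $c\ge1/3$.

\begin{rem}
One may often use a smaller number than $N(X)$. First, $\delta$ is a deformation
invariant, so in Theorem \ref{degree} the algebraic classes may be counted on
any Fano deformation of $X$. Secondly, the only properties of $\Aa$ that we used
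are that it is a graded subspace of the even cohomology, contains $\pt$, and is
preserved by all the $A(q)$. All the bounds in terms of $N$ remain true for the
dimension of any such subspace.
\end{rem}

\section{Remaining questions}\label{s4}

Theorem \ref{degree} reduces problem (b) to a question on cohomology alone.

\begin{question}
Is there a constant $C$ such that every Fano manifold of dimension $n$ has a
Fano deformation $X$ with $N(X)\le C^n$?
\end{question}

There is no similar reduction for problem (a). The Grassmannians have Picard
number one, and their total Betti number is not bounded by a polynomial in their
dimension.

We do not know whether the factor $\frac12(n+1)^2$ is needed. For the projective
space, $\delta$ and $N$ are equal.

\begin{question}
Does every Fano manifold satisfy $\delta(X)\le N(X)$?
\end{question}

Finally, the classes $\gamma$ of Theorem \ref{cone} are obtained as differences
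of exponents in a determinant. The proof does not show that they are themselves
classes of free curves.

\appendix
\section*{Appendix: towers of projective bundles}

The manifolds below are of the type considered in \cite{De}. We include the
computation in order to compare their degree with their cohomology.

Let $s_1,\dots,s_k$ be positive integers. Put $\sigma_i=s_1+\dots+s_i$ and
$n=\sigma_k$. Consider non-negative real variables $t_{ij}$, where $1\le i\le k$
and $0\le j\le s_i$, and the polytope $P$ defined by
\[
  \sum_jt_{ij}=1+s_i\,t_{i+1,0}\quad(i<k),\qquad\sum_jt_{kj}=s_k+1 .
\]
The right-hand sides are positive. So a vertex of $P$ is obtained by choosing,
for each $i$, the only index $j$ with $t_{ij}\ne0$. The other $n$ variables form
a system of integral coordinates on the affine span of $P$. The point where all
the $t_{ij}$ equal $1$ lies at lattice distance one from every facet. Hence $P$
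is the anticanonical polytope of a toric Fano manifold $X$ of dimension $n$ and
Picard number $k$. Its cohomology is generated by divisors, and $N(X)$ is the
number of vertices, $\prod_i(s_i+1)$.

\begin{lemA}
$(-K_X)^n\ge\prod_{i=1}^k s_i^{\sigma_i}$.
\end{lemA}

\begin{proof}
Let $V_i(L)$ be the volume of the polytope defined by the first $i$ equations,
when the right-hand side of the $i$-th one is replaced by $L>0$. Then
$V_1(L)=L^{s_1}/s_1!$, and $V_{i+1}(L)$ is the integral of $V_i(1+s_it_0)$ over
the simplex $t_0+\dots+t_{s_{i+1}}=L$. On such a simplex of dimension $s$, the
integral of $t_0^p/p!$ is $L^{p+s}/(p+s)!$. By induction,
\[
  V_i(L)\ge\frac{L^{\sigma_i}}{\sigma_i!}\prod_{j<i}s_j^{\sigma_j}.
\]
It remains to note that $(-K_X)^n=n!\,\vol P=n!\,V_k(s_k+1)$.
\end{proof}

\begin{corA}
\leavevmode
\begin{itemize}
\item[\rm(i)] For $n=3k$, there is a toric Fano manifold of dimension $n$ and
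Picard number $k$ with $(-K_X)^n\ge3^{n^2/6}$.
\item[\rm(ii)] For fixed $k$ and large $n$, there is a toric Fano manifold of
dimension $n$ and Picard number $k$ with
\[
  \delta(X)\ge c_k\,N(X),\qquad N(X)\ge c_k\,\frac{n^k}{(\log n)^{k-1}},
\]
where $c_k>0$ depends only on $k$.
\item[\rm(iii)] There are no constants $C$, $a$ and $\theta<1$ such that
$\delta(X)\le C\,n^aN(X)^\theta$ for all Fano manifolds.
\end{itemize}
\end{corA}

\begin{proof}
For (i), take all the $s_i$ equal to $3$.

For (ii), take $s_2=\dots=s_k=\lfloor n/\log n\rfloor$ and let $s_1$ make up the
sum $n$. Put $\Pi=\prod_is_i$. Then $\Pi\le n^k$, $\Pi\le N(X)\le2^k\Pi$ and
$1-s_1/n\le(k-1)/\log n$. By Lemma A.1,
\[
  \delta(X)\ge\Pi^{\,s_1/n}\ge\exp(-k(k-1))\,\Pi ,
\]
and both inequalities follow.

To get (iii), apply (ii) with $k>a/(1-\theta)$.
\end{proof}

\end{document}
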